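\documentclass[11pt]{article}
\renewcommand{\baselinestretch}{1.15}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{rems}{Remarks}
\newenvironment{remarks}{\begin{rems}\begin{enumerate}}{\end{enumerate}\end{rems}}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}
\newcommand{\comps}{{\mathbb C}}
\newcommand{\posints}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}_2}
\newcommand{\Mat}{{\mathbb M}}
\newcommand{\Av}{{\mathbb E}}
\newcommand{\tensor}{\otimes}
\newcommand{\Tensor}{\hat{\otimes}}
\newcommand{\cstar}{{C^\ast}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\A}{{\mathfrak A}}
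\newcommand{\Sim}{{\mathfrak S}}
\newcommand{\Nuc}{{\mathfrak N}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\bd}{{\boldsymbol d}}
\newcommand{\balpha}{{\boldsymbol \alpha}}
\newcommand{\LC}{\operatorname{LC}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Must an amenable subalgebra of $\B(\ell^p)$\\ have the approximation property?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Amenable $\cstar$-algebras are nuclear and therefore have the approximation property. We show that this fails on $\ell^p$ for every $p \in [1,\infty) \setminus \{2\}$: each closed subspace of $c_0$ is isomorphic to a complemented subspace of a $1$-amenable closed subalgebra of $\B(\ell^p)$. The algebra is spanned by a locally finite group of signed permutation matrices, and it can be chosen either commutative and semisimple or simple with a unique trace. The construction works on every space $\ell^p(E)$ that is not isomorphic to a Hilbert space, and thus yields a characterization of Hilbert spaces. In the opposite direction, we obtain simple, unital, $p$-nuclear algebras that are not amenable. Finally, we exhibit a single operator on $\ell^p$ that lies in no amenable subalgebra of $\B(\ell^p)$. This gives an elementary proof of the non-amenability of $\B(\ell^p)$ for $p \neq 2$.
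\end{abstract}

\section*{Introduction}

Amenable Banach algebras go back to B.\ E.\ Johnson's memoir \cite{Joh1}, and the deepest theorem about them concerns $\cstar$-algebras: A.\ Connes proved that an amenable $\cstar$-algebra is nuclear (\cite{Con}), and U.\ Haagerup proved the converse (\cite{Haa}). By \cite{CE2} and \cite{Kir}, the identity map of a nuclear $\cstar$-algebra is a pointwise limit of contractions that factor through matrix algebras. A cohomological condition on the product thus forces the underlying Banach space to have Grothendieck's approximation property.

This is one way of seeing that $\B(\ell^2)$ is not amenable, because $\B(\ell^2)$ lacks the approximation property (\cite{Sza}). The same defect is shared by $\B(\ell^p)$ for $p \in (1,\infty)$, but no version of Connes' theorem was available on $\ell^p$, and the amenability of $\B(\ell^p)$ remained undecided for almost forty years. C.\ J.\ Read settled the case $p=1$ (\cite{Rea}; see also \cite{Oza}). M.\ Daws and V.\ Runde reduced the remaining cases to a problem about compact operators (\cite{DR}), which Runde then solved with the help of Kazhdan's property (T) (\cite{Run}). These arguments show that one particular algebra is not amenable. They leave open what the amenable algebras of operators on $\ell^p$ look like.

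That question has gained weight with the development, led by N.\ C.\ Phillips, of a theory of operator algebras on $L^p$-spaces (see \cite{Gar} for a survey). There is a notion of $p$-nuclearity, due to G.\ An, J.-J.\ Lee, and Z.-J.\ Ruan (\cite{ALR}), and the standard amenable examples enjoy it: spatial UHF algebras, Cuntz algebras, and the reduced algebras of discrete amenable groups (\cite{Phi1}, \cite{Phi2}, \cite{WZ}, \cite{ALR}). For $p \in (1,\infty)$, the reduced algebra of a discrete group is $p$-nuclear only if the group is amenable (\cite{Wan}). Z.\ Wang and S.\ Zhu have pointed out that amenability and $p$-nuclearity do not literally coincide (\cite{WZ}): $\ell^1(G)$ is $1$-nuclear for every discrete group $G$, and $p$-nuclearity, being defined through contractive maps, is sensitive to the choice of norms. The isomorphic content of Connes' theorem is untouched by these examples:
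\begin{itemize}
\item Does every amenable closed subalgebra of $\B(\ell^p)$ have the approximation property?
\item Is this true at least for the closed linear span of an amenable group of isometries?
\end{itemize}

In this paper, we answer both questions in the negative for every $p \in [1,\infty) \setminus \{2\}$.

Our first result is that the Lipschitz algebra of a totally disconnected compact metric space, formed by completing the locally constant functions, is the fixed point algebra of a compact group acting on a commutative, $1$-amenable subalgebra of $\B(\ell^p)$. The only property of $\ell^p$ that we use is that the Walsh matrices are not uniformly bounded on it.

From this we deduce our main theorem: every closed subspace of $c_0$ is isomorphic to a complemented subspace of such an algebra. As a consequence, a Banach space $E$ is isomorphic to a Hilbert space if and only if every bounded amenable group of operators on $\ell^2(E)$ spans a Banach algebra with the approximation property.

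Next, we show that the examples can be made simple with a unique trace. The same device produces simple, unital, $p$-nuclear algebras that are not amenable, so that Haagerup's half of the theorem fails for $p \neq 2$ as well.

Finally, we return to $\B(\ell^p)$ itself. We prove that the direct sum of the normalized Walsh matrices lies in no amenable subalgebra of $\B(\ell^p)$, and that $\B(\ell^p)$ does not even embed into an amenable algebra of operators on an $L^p$-space. The proof takes about a page and needs neither expanders nor property (T).

\section{Permutation algebras and Walsh matrices}

All Banach spaces are complex, and $\Tensor$ is the projective tensor product. For a Banach algebra $\A$, we write $a \cdot (b \tensor c) := ab \tensor c$, $(b \tensor c) \cdot a := b \tensor ca$, and $\Delta(b \tensor c) := bc$. By \cite{Joh2}, $\A$ is amenable if and only if it has an \emph{approximate diagonal}, i.e., a bounded net $(\bd_\lambda)_\lambda$ in $\A \Tensor \A$ with
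\[
  a \cdot \bd_\lambda - \bd_\lambda \cdot a \to 0 \quad\text{and}\quad a \Delta \bd_\lambda \to a \qquad (a \in \A).
\]
It is \emph{$1$-amenable} if the net can be taken from the closed unit ball. Adjoining an identity preserves amenability, and in a unital amenable algebra one can arrange that $\Delta \bd_\lambda = 1$ for all $\lambda$ (see \cite{LoA}).

Throughout, $p \in [1,\infty)$, and $E$ is a non-zero Banach space. A scalar matrix indexed by a set $I$ is regarded as an operator on $\ell^p(I,E)$ and normed accordingly. If $I$ is countably infinite, we identify $\ell^p(I,E)$ with $\ell^p(E) := \ell^p(\posints,E)$. A \emph{signed permutation matrix} has exactly one non-zero entry, equal to $\pm 1$, in each row and each column; it acts isometrically.

\begin{definition}
A \emph{permutation algebra} on $\ell^p(E)$ is the closed linear span in $\B(\ell^p(E))$ of an increasing sequence $G_0 \subset G_1 \subset \cdots$ of finite groups of signed permutation matrices.
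\end{definition}

\begin{remarks}
\item Every permutation algebra is $1$-amenable: $\bd_n := |G_n|^{-1} \sum_{g \in G_n} g \tensor g^{-1}$ has norm one, commutes with $G_n$, and satisfies $\Delta \bd_n = 1$.
\item A permutation algebra on $\ell^2$ is an approximately finite-dimensional $\cstar$-algebra.
\end{remarks}

Let $H$ be a finite-dimensional vector space over the field $\F$. Its characters form a basis $\hat{H}$ of the space of all functions $H \to \comps$. For such a function $f$, let $M_f$ be the matrix of multiplication by $f$ with respect to this basis. Then $f \mapsto M_f$ is an injective unital homomorphism, and $M_f$ is a signed permutation matrix if and only if $\pm f$ is a character. If $s \in H$ and $\xi$ is the coefficient vector of the indicator function of $\{s\}$, then $M_f \xi = f(s) \xi$ for all $f$. Testing on vectors $(\xi \tensor x_j)_{j}$ with $x_j \in E$, we obtain
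\begin{equation} \label{eval0}
  \| [f_{i,j}(s)] \| \leq \| [M_{f_{i,j}}] \|
\end{equation}
for every finite square matrix $[f_{i,j}]$ of functions on $H$.

For $k \geq 0$, let $H_k := \F^k \times \F^k$, and define $q_k \colon H_k \to \F$ by $q_k(s,s') := s \cdot s' = \sum_i s_i s_i'$. Set
\[
  W_k := M_{(-1)^{q_k}} \qquad\text{and}\qquad w_k := \| W_k \|,
\]
so that $w_0 = 1$. We index the characters of $H_k$ by pairs $(a,b) \in H_k$ in the usual way. Since
\[
  (-1)^{s \cdot s'} = 2^{-k} \sum_{a,b \in \F^k} (-1)^{a \cdot b} (-1)^{a \cdot s + b \cdot s'},
\]
the entry of $W_k$ in row $(a,b)$ and column $(a',b')$ is $2^{-k} (-1)^{(a+a') \cdot (b+b')}$. Up to signs and the order of the rows, $W_k$ is thus the orthogonal Walsh matrix of order $4^k$. It is real and symmetric, and $W_k^2 = 1$.

\begin{lemma} \label{walsh}
The following hold:
\begin{items}
\item $w_{k+1} \leq 2 w_k$ for $k \geq 0$;
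\item if $E = \comps$, then $w_k = 4^{k |1/p - 1/2|}$;
\item if $\ell^p(E)$ is not isomorphic to a Hilbert space, then $\sup_k w_k = \infty$.
\end{items}
\end{lemma}

\begin{proof}
After relabeling, $W_{k+1} = W_1 \tensor W_k$, and $2W_1$ is a sum of four signed permutation matrices. This gives (i).

Let $E = \comps$ and $n := 4^k$. Comparing the $\ell^p$-norm with the $\ell^2$-norm yields $w_k \leq n^{|1/p-1/2|}$. On the other hand, $W_k$ interchanges a standard unit vector and a vector of norm $n^{1/p-1/2}$. This proves (ii), and also (iii) for $p \neq 2$.

Suppose that $p = 2$ and $w := \sup_k w_k < \infty$. Given $x_1, \ldots, x_k \in E$, let $\xi \in \ell^2(\hat{H}_k,E)$ have the entry $x_i$ at $(e_i,0)$, where $e_1, \ldots, e_k$ is the standard basis of $\F^k$, and zeros elsewhere. The entry of $W_k \xi$ at $(a,b)$ is $\pm 2^{-k} \sum_i (-1)^{b_i} x_i$. As $W_k^2 = 1$, it follows that
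\[
  \frac{1}{w^2} \sum_{i=1}^k \| x_i \|^2 \leq \frac{1}{2^k} \sum_{b \in \F^k} \Big\| \sum_{i=1}^k (-1)^{b_i} x_i \Big\|^2 \leq w^2 \sum_{i=1}^k \| x_i \|^2.
\]
Hence, $E$ has type $2$ and cotype $2$. By Kwapie\'n's theorem (\cite{Kwa}), $E$ is isomorphic to a Hilbert space, and then so is $\ell^2(E)$.
\end{proof}

For a compact space $K$, let $\LC(K)$ be the algebra of locally constant functions on $K$.

\begin{definition}
Let $K$ be a totally disconnected, compact, metrizable space. A \emph{system} on $K$ is a sequence $\balpha$ of maps $\alpha_j \colon H_{k_j} \to K$ such that the union of their ranges is dense and the block diagonal matrix
\[
  \pi(f) := \bigoplus_{j=1}^\infty M_{f \circ \alpha_j}
\]
is bounded on $\ell^p(E)$ for each $f \in \LC(K)$. We write $\A(\balpha)$ for the closure of $\pi(\LC(K))$ in $\B(\ell^p(E))$.
\end{definition}

By (\ref{eval0}), the map $\pi(f) \mapsto f$ extends to a contractive homomorphism $a \mapsto \hat{a}$ from $\A(\balpha)$ to the continuous functions on $K$. By continuity, $a = \bigoplus_j M_{\hat{a} \circ \alpha_j}$ for each $a \in \A(\balpha)$, so that this homomorphism is injective. In particular, $\A(\balpha)$ is commutative and semisimple. We write $a(\omega)$ for $\hat{a}(\omega)$ and evaluate matrices entrywise. The algebra $\Mat_n(\A(\balpha))$ is normed as an algebra of operators on the $\ell^p$-sum of $n$ copies of $\ell^p(E)$, and (\ref{eval0}) gives
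\begin{equation} \label{eval}
  \| a(\omega) \| \leq \| a \| \qquad (a \in \Mat_n(\A(\balpha)), \ \omega \in K).
\end{equation}

\section{Lipschitz algebras as fixed point algebras}

Let $(Z,\varrho)$ be a non-empty, totally disconnected, compact metric space. Every $g \in \LC(Z)$ has a finite Lipschitz constant $\Lip(g)$. We denote by $\Lambda(Z)$ the closure of $\LC(Z)$ in the Banach algebra of all Lipschitz functions on $Z$, normed by $\| g \|_{\Lip} := \| g \|_\infty + \Lip(g)$.

The link with Walsh matrices is this. If $f \colon H_k \to \comps$ takes the value $u$ where $q_k = 0$ and the value $v$ where $q_k = 1$, then
\begin{equation} \label{twovalued}
  M_f = \frac{u+v}{2}\, 1 + \frac{u-v}{2}\, W_k.
\end{equation}
The norm of $M_f$ therefore measures a difference quotient between two points at distance about $1/w_k$. We shall replace each point of $Z$ by a large set, so that these difference quotients all become multiplier norms on affine subspaces of one group. The following lemma will allow us to undo the enlargement by averaging.

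\begin{lemma} \label{witt}
Let $\Gamma_m$ be the group of all affine bijections $\gamma$ of $H_m$ with $q_m \circ \gamma = q_m$. Then $\Gamma_m$ acts transitively on each level set of $q_m$.
\end{lemma}

\begin{proof}
Let $q_m(a) = q_m(b)$, and set $u := a+b$. The function $\lambda(s) := q_m(s+u) + q_m(s) + 1$ is affine and invariant under translation by $u$. Hence, $\gamma(s) := s + \lambda(s) u$ is an affine involution. It moves $s$ only if $q_m(s+u) = q_m(s)$, so that $\gamma \in \Gamma_m$. As $\lambda(a) = 1$, we have $\gamma(a) = b$.
\end{proof}

\begin{theorem} \label{fixed}
Suppose that $\ell^p(E)$ is not isomorphic to a Hilbert space, and let $Z$ be a totally disconnected, compact metric space. Then there is a system $\balpha$ such that:
\begin{items}
\item $\A(\balpha)$ is a permutation algebra on $\ell^p(E)$;
\item $\Lambda(Z)$ is isomorphic to the fixed point algebra of a strongly continuous action of a compact group on $\A(\balpha)$ by isometric automorphisms.
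\end{items}
In particular, $\Lambda(Z)$ is isomorphic to a complemented subspace of $\A(\balpha)$.
\end{theorem}

\begin{proof}
Rescaling $\varrho$, we may suppose that $Z$ has diameter at most one. As a topological space, we identify $Z$ with a closed subset of $\F^\posints$. By compactness, there are $L_i \geq 1$ such that
\[
  \varrho(t,t') \geq 1/L_i \qquad (t,t' \in Z, \ t_i \neq t_i').
\]
For $L \geq 1$, let $\kappa(L)$ be the least $k$ with $w_k \geq L$. By Lemma \ref{walsh}, this defines a non-decreasing function $\kappa$ with
\begin{equation} \label{tune}
  L \leq w_{\kappa(L)} \leq 2L.
\end{equation}
Set $m_i := \kappa(L_i)+1$ and $\Omega := \prod_{i=1}^\infty H_{m_i}$, and define
\[
  Q \colon \Omega \to \F^\posints, \quad \omega \mapsto (q_{m_i}(\omega_i))_{i=1}^\infty, \qquad\text{and}\qquad K := Q^{-1}(Z).
\]

For $t,t' \in Z$, let $k = k(t,t')$ be $\kappa(1/\varrho(t,t'))$ if $t \neq t'$ and $0$ if $t = t'$. Let ${\mathcal E}(t,t')$ consist of all affine maps $\alpha \colon H_k \to \Omega$ such that
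\[
  Q(\alpha(s)) = \begin{cases} t & \text{if $q_k(s) = 0$,} \\ t' & \text{if $q_k(s) = 1$.} \end{cases}
\]
These maps take their values in $K$. We claim that ${\mathcal E}(t,t') \neq \emptyset$, and construct an element coordinate by coordinate. If $t_i = t_i'$, use a constant map whose value $u$ satisfies $q_{m_i}(u) = t_i$. If $t_i \neq t_i'$, then $k \leq \kappa(L_i) < m_i$. Write $H_{m_i} = H_k \times H_{m_i-k}$, choose $u$ with $q_{m_i-k}(u) = t_i$, and use the map $s \mapsto (s,u)$. It satisfies $q_{m_i}(s,u) = q_k(s) + t_i$, as required.

Let $\mathcal E$ be the union of all the sets ${\mathcal E}(t,t')$. For each $k$, the members of $\mathcal E$ with domain $H_k$ form a subset of the compact metrizable space $K^{H_k}$. Choose a countable dense subset for each $k$, and list all the chosen maps in a sequence $\balpha$. As $\mathcal E$ contains every map $H_0 \to K$, their ranges have dense union. For $f \in \LC(K)$, the function $f \circ \alpha$ is locally constant in $\alpha$, so that
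\begin{equation} \label{norm}
  \| \pi(f) \| = \sup_{\alpha \in \mathcal E} \| M_{f \circ \alpha} \|.
\end{equation}

If $\chi$ is a continuous character of $\Omega$ and $\alpha$ is affine, then $\pm \chi \circ \alpha$ is a character. Thus, $\pi(\chi|_K)$ is a signed permutation matrix. The characters that depend only on the first $n$ coordinates give a finite group $G_n$ of such matrices. Each $f \in \LC(K)$ depends on finitely many coordinates, and is therefore a linear combination of restricted characters. Hence, $\balpha$ is a system, and (i) holds.

The compact group $\Gamma := \prod_i \Gamma_{m_i}$ acts on $\Omega$ by affine homeomorphisms. By Lemma \ref{witt}, its orbits are the fibers of $Q$. In particular, each $\gamma \in \Gamma$ leaves $K$ invariant, and $\alpha \mapsto \gamma \circ \alpha$ permutes $\mathcal E$. By (\ref{norm}), $\pi(f) \mapsto \pi(f \circ \gamma^{-1})$ extends to an isometric automorphism of $\A(\balpha)$. The action so defined is strongly continuous because each $f \in \LC(K)$ has an open stabilizer. Averaging over $\Gamma$ is thus a norm one projection onto the fixed point algebra. The average of $f \in \LC(K)$ is locally constant and constant on the fibers of $Q$, and so equals $g \circ Q$ for some $g \in \LC(Z)$. Consequently, the fixed point algebra is the closure of $\{ \pi(g \circ Q) : g \in \LC(Z) \}$.

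Let $g \in \LC(Z)$, let $t \neq t'$, and let $\alpha \in {\mathcal E}(t,t')$. From (\ref{twovalued}) and (\ref{tune}), we get
\[
  \frac{|g(t)-g(t')|}{2 \varrho(t,t')} - \| g \|_\infty \leq \| M_{g \circ Q \circ \alpha} \| \leq \frac{|g(t)-g(t')|}{\varrho(t,t')} + \| g \|_\infty.
\]
For $\alpha \in {\mathcal E}(t,t)$, the norm in the middle is $|g(t)|$. As none of the sets ${\mathcal E}(t,t')$ is empty, (\ref{norm}) yields
\[
  \| \pi(g \circ Q) \| \leq \| g \|_{\Lip} \leq 5 \| \pi(g \circ Q) \|,
\]
which proves (ii).
\end{proof}

\begin{remark}
The prototype for this phenomenon is L.\ Schwartz's counterexample to spectral synthesis (\cite{Sch}): the rotation invariant members of the amenable algebra $A({\mathbb R}^3)$ are differentiable away from the origin. Here the spheres are replaced by quadrics over $\F$, and it is the freedom to select the family $\mathcal E$ that lets us prescribe the metric.
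\end{remark}

\section{Amenability without the approximation property}

We now have to find complemented subspaces of $\Lambda(Z)$. We do so by averaging derivatives over a compact set, a method introduced by G.\ Godefroy and N.\ J.\ Kalton (\cite{GK}). It was used in \cite{GO}, and for Cantor sets in \cite{HLP}, to produce Lipschitz-free spaces without the approximation property. For our purpose, the linear functions must be limits in Lipschitz norm of locally constant ones. This is the reason for working with subspaces of $c_0$.

\begin{lemma} \label{rowcol}
Every infinite-dimensional closed subspace of $c_0$ is isomorphic to a closed subspace $Y$ of $c_0$ with a biorthogonal system $(y_n,y_n^\ast)_{n=1}^\infty$ in $Y \times Y^\ast$ such that the $y_n$ span a dense subspace of $Y$ and the matrix $[y_n(j)]_{j,n}$ has only finitely many non-zero entries in each row and each column.
\end{lemma}

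\begin{proof}
Let $Y_0$ be the given space. It is separable, and the coordinate functionals separate its points. Markushevich's biorthogonalization (see \cite[Lemma 1.21]{HMVZ}) therefore provides a biorthogonal system $(x_n,x_n^\ast)_{n=1}^\infty$ such that the $x_n$ span a dense subspace of $Y_0$ and the $x_n^\ast$ have the same linear span as the coordinate functionals restricted to $Y_0$. For each $j$, we then have $x_n(j) = 0$ for all but finitely many $n$.

Let $y_n$ arise from $x_n$ by replacing a tail with zeros, so far out that $\sum_n \| y_n - x_n \| \| x_n^\ast \| < 1$. Then $Ux := x + \sum_n \langle x, x_n^\ast \rangle (y_n - x_n)$ defines an isomorphism of $Y_0$ onto a closed subspace $Y$ of $c_0$ with $Ux_n = y_n$. Set $y_n^\ast := x_n^\ast \circ U^{-1}$.
\end{proof}

\begin{proposition} \label{lipcomp}
For each closed subspace $Y$ of $c_0$, there is a totally disconnected, compact metric space $Z$ such that $Y$ is isomorphic to a complemented subspace of $\Lambda(Z)$.
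\end{proposition}

\begin{proof}
Finite-dimensional subspaces are complemented in $c_0$, so we may suppose that $Y$ is as in Lemma \ref{rowcol}. Set $c_{j,n} := y_n(j)$, $c_j := (c_{j,n})_{n=1}^\infty$, and $S_j := \{ n : c_{j,n} \neq 0 \}$. Each $S_j$ is finite, and each $n$ lies in only finitely many $S_j$. We ignore those $j$ for which $S_j$ is empty, as the $j$-th coordinate then vanishes on $Y$. The functional $\sum_n c_{j,n} y_n^\ast$ is the $j$-th coordinate functional on $Y$, so that
\begin{equation} \label{coord}
  \Big\| \sum_{n \in S_j} c_{j,n} y_n^\ast \Big\| \leq 1.
\end{equation}

Choose $\epsilon_n > 0$ with $\sum_n \epsilon_n \| y_n^\ast \| \leq 1$, and let $D_n := \{ z \in \comps : |z| \leq \epsilon_n \}$. Let $\phi_n$ be a smooth probability density on $\comps$ supported in $\frac{1}{2} D_n$. With $\partial := \frac{1}{2} \big( \frac{\partial}{\partial x} - i \frac{\partial}{\partial y} \big)$, integration by parts gives
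\begin{equation} \label{parts}
  \int \partial \phi_n = 0 \qquad\text{and}\qquad -\int z \, \partial \phi_n(z) \, dz = 1.
\end{equation}
Here and below, integrals are taken with respect to Lebesgue measure. In several variables, we write $\partial_n$ for $\partial$ applied to the variable $z_n$, and $\nabla_v$ for the real directional derivative along $v$. Then
\begin{equation} \label{wirt}
  \sum_{n \in S_j} c_{j,n} \partial_n = \tfrac{1}{2} (\nabla_{c_j} - i \nabla_{i c_j}).
\end{equation}

Let $\Phi_j(z) := \prod_{n \in S_j} \phi_n(z_n)$ for $z \in \comps^{S_j}$. Choose $\sigma_j > 0$ so small that $\sigma_j |c_{j,n}| \leq \epsilon_n/2$ for $n \in S_j$ and
\begin{equation} \label{diffq}
  \int \left| \frac{\Phi_j(z - \sigma_j v) - \Phi_j(z)}{\sigma_j} + \nabla_v \Phi_j(z) \right| dz \leq 1 \qquad (v = c_j, \, i c_j).
\end{equation}
Then choose $\eta_n > 0$ such that
\begin{equation} \label{mesh1}
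  2 |S_j| \, \eta_n \| y_n^\ast \| \leq \sigma_j \qquad \text{whenever $n \in S_j$}
\end{equation}
and
\begin{equation} \label{mesh2}
  \sum_{n=1}^\infty \eta_n \| \partial \phi_n \|_1 \| y_n \| \| y_n^\ast \| < 1.
\end{equation}
This is possible because (\ref{mesh1}) imposes only finitely many conditions on each $\eta_n$. Let $r_n \colon \comps \to D_n$ be a Borel map with finite range $V_n$ such that $|r_n(z) - z| \leq \eta_n$ for $z \in D_n$. Define
\[
  Z := \Big\{ \sum_{n=1}^\infty v_n y_n^\ast : v_n \in V_n \Big\} \subset Y^\ast
  \qquad\text{and}\qquad
  r \colon \comps^\posints \to Z, \quad z \mapsto \sum_{n=1}^\infty r_n(z_n) y_n^\ast.
\]
With the norm metric, $Z$ is homeomorphic to $\prod_n V_n$, and hence compact and totally disconnected.

For $y \in Y$, let $Jy$ be the function $t \mapsto \langle y,t \rangle$ on $Z$. Then $\| Jy \|_{\Lip} \leq 2 \| y \|$, and each $Jy_n$ is locally constant. Thus, $J$ is a bounded operator from $Y$ into $\Lambda(Z)$.

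To obtain an operator in the other direction, let $g \in \LC(Z)$. The bounded Borel function $F := g \circ r$ depends on finitely many variables only. For large $N$, we regard it as a function on $\comps^N$, put $\Psi(z) := \phi_1(z_1) \cdots \phi_N(z_N)$, and set
\[
  \lambda_n(g) := -\int_{\comps^N} F \, \partial_n \Psi \qquad (n \leq N).
\]
This number does not depend on $N$. By (\ref{parts}), it is zero if $F$ does not depend on $z_n$. Hence,
\[
  Pg := \sum_{n=1}^\infty \lambda_n(g) y_n
\]
is a finite sum and defines a linear map $P \colon \LC(Z) \to Y$.

We claim that $\| Pg \| \leq 2 \| g \|_{\Lip}$. Fix $j$, and take $N \geq \max S_j$. By (\ref{wirt}), the $j$-th coordinate of $Pg$ is
\[
  -\frac{1}{2} \int F \, \nabla_{c_j} \Psi + \frac{i}{2} \int F \, \nabla_{i c_j} \Psi.
\]
Let $v$ be $c_j$ or $ic_j$. From (\ref{diffq}) and a change of variables, we obtain
\[
  \left| \int F \, \nabla_v \Psi \right| \leq \| g \|_\infty + \frac{1}{\sigma_j} \int |F(z + \sigma_j v) - F(z)| \, \Psi(z) \, dz.
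\]
Suppose that $\Psi(z) \neq 0$, and extend $z$ by zeros to an element of $\comps^\posints$. For $n \in S_j$, both $z_n$ and $z_n + \sigma_j v_n$ lie in $D_n$, and for all other $n$ they coincide. By (\ref{coord}) and (\ref{mesh1}),
\[
  \| r(z + \sigma_j v) - r(z) \| \leq \sigma_j \Big\| \sum_{n \in S_j} v_n y_n^\ast \Big\| + 2 \sum_{n \in S_j} \eta_n \| y_n^\ast \| \leq 2 \sigma_j.
\]
It follows that $| \int F \, \nabla_v \Psi | \leq \| g \|_\infty + 2 \Lip(g)$, which proves the claim. Thus, $P$ extends to a bounded operator from $\Lambda(Z)$ to $Y$.

For $g = Jy_n$, we have $F(z) = r_n(z_n)$. Therefore, $PJy_n = \theta_n y_n$ with $\theta_n := -\int r_n \, \partial \phi_n$, and (\ref{parts}) shows that $|\theta_n - 1| \leq \eta_n \| \partial \phi_n \|_1$. Now (\ref{mesh2}) implies $\| PJ - \id_Y \| < 1$. So $PJ$ is invertible, $J$ is an isomorphism onto its range, and $J(PJ)^{-1}P$ is a projection onto that range.
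\end{proof}

Theorem \ref{fixed} and Proposition \ref{lipcomp} together give our main result:

\begin{theorem} \label{main}
Suppose that $\ell^p(E)$ is not isomorphic to a Hilbert space, and let $Y$ be a closed subspace of $c_0$. Then there is a permutation algebra of the form $\A(\balpha)$ on $\ell^p(E)$ that has a complemented subspace isomorphic to $Y$.
\end{theorem}

The approximation property passes to complemented subspaces, and $c_0$ has a closed subspace without it (\cite{Dav}). Taking $E = \comps$, we obtain:

\begin{corollary} \label{noAP}
For $p \in [1,\infty) \setminus \{2\}$, there is a separable, unital, commutative, semisimple, $1$-amenable closed subalgebra of $\B(\ell^p)$ that does not have the approximation property.
\end{corollary}

Taking $p = 2$ instead shows that Connes' theorem is tied to Hilbert space:

\begin{corollary} \label{hilbert}
For a non-zero Banach space $E$, the following are equivalent:
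\begin{items}
\item $E$ is isomorphic to a Hilbert space;
\item whenever $G$ is a bounded group of invertible operators on $\ell^2(E)$ that is amenable as a discrete group, the closed linear span of $G$ has the approximation property;
\item every commutative permutation algebra on $\ell^2(E)$ has the approximation property.
\end{items}
\end{corollary}

\begin{proof}
Suppose that (i) holds. Averaging an equivalent inner product on $\ell^2(E)$ with an invariant mean, we may suppose that $G$ consists of unitaries. Its closed linear span is then a $\cstar$-algebra, which is amenable because it contains a dense homomorphic image of $\ell^1(G)$. By \cite{Con} and \cite{CE2}, it has the approximation property. This proves (ii).

Locally finite groups are amenable, so that (ii) implies (iii). By Theorem \ref{main} and \cite{Dav}, (iii) implies (i).
\end{proof}

\begin{remarks}
\item Corollary \ref{noAP} is false for $p = 2$ even though it does not mention an involution: a commutative amenable subalgebra of $\B(\ell^2)$ is similar to a $\cstar$-algebra (\cite{MP}).
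\item The Choi--Effros lifting theorem (\cite{CE1}) has no analog for amenable algebras on $\ell^p$ either. Let $\A$ be the permutation algebra in Corollary \ref{noAP}, and let $\mathfrak E$ consist of the convergent sequences $(a_n)_n$ with $a_n \in \operatorname{span} G_n$. Then $\mathfrak E$ is a closed subalgebra of $\B(\ell^p(\ell^p))$, and taking limits is a homomorphism from $\mathfrak E$ onto $\A$. It has no bounded linear right inverse, since the coordinates of such a map would be finite rank operators converging pointwise to $\id_\A$.
\end{remarks}

\section{Simple examples}

One might hope that the pathology is due to the rich ideal structure of $\A(\balpha)$. To see that it is not, we adapt K.\ R.\ Goodearl's construction of simple $\cstar$-algebras (\cite{Goo}). The averaging over signed permutation matrices in the proof is borrowed from \cite{Phi1}.

Let $\balpha$ be a system on $K$, let $\A := \A(\balpha)$, and let $X := \ell^p(E)$. Choose a sequence $(\omega_n)_{n=0}^\infty$ that has every point of $K$ as a cluster point, and define
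\[
  \varphi_n \colon \Mat_{2^n}(\A) \to \Mat_{2^{n+1}}(\A), \quad a \mapsto \begin{bmatrix} a & 0 \\ 0 & a(\omega_n) \end{bmatrix}.
\]
For $a \in \Mat_{2^n}(\A)$ and $m > n$, the matrix $(\varphi_{m-1} \circ \cdots \circ \varphi_n)(a)$ is block diagonal with $2^{m-n}$ blocks. The first block is $a$, and the others consist of $2^{m-l-1}$ copies of $a(\omega_l)$ for $l = n, \ldots, m-1$. Let $\iota_n(a)$ be the block diagonal operator on $\ell^p(X)$ having all these matrices as upper left corners. By (\ref{eval}), $\iota_n$ is an isometric unital homomorphism, and $\iota_{n+1} \circ \varphi_n = \iota_n$. We set
\[
  \Sim(\balpha) := \overline{\bigcup_{n=0}^\infty \iota_n(\Mat_{2^n}(\A))} \subset \B(\ell^p(X)) \cong \B(\ell^p(E)).
\]
The matrix entries $x_{i,j} \in \B(X)$ of each $x \in \Sim(\balpha)$ belong to $\A$. Compression to the upper left corner is thus a contraction $C_n \colon \Sim(\balpha) \to \Mat_{2^n}(\A)$ with $C_n \circ \iota_n = \id$.

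By a \emph{trace} on a unital Banach algebra, we mean a bounded functional $\tau$ with $\tau(1) = 1$ and $\tau(xy) = \tau(yx)$ for all $x$ and $y$.

\begin{proposition} \label{goodearl}
The algebra $\Sim := \Sim(\balpha)$ is simple and has a unique trace. If $\A(\balpha)$ is a permutation algebra, then so is $\Sim$.
\end{proposition}

\begin{proof}
Let $\tr$ denote the mean of the diagonal entries of a matrix. The formulae
\[
  \tau(\iota_n(a)) := \sum_{l=n}^\infty 2^{n-l-1} \tr a(\omega_l) \qquad (a \in \Mat_{2^n}(\A))
\]
are compatible with the maps $\varphi_n$ and define a trace of norm one on $\Sim$.

For $x \in \Sim$, let $A_m(x)$ be the average of $\iota_m(u) x \iota_m(u)^{-1}$ over all scalar signed permutation matrices $u$ of order $2^m$. If $b \in \Mat_{2^m}(\A)$, then $A_m(\iota_m(b)) = \iota_m(\diag(\tr b, \ldots, \tr b))$. For $b = (\varphi_{m-1} \circ \cdots \circ \varphi_n)(a)$, we have
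\[
  \tr b = 2^{n-m} \tr a + \sum_{l=n}^{m-1} 2^{n-l-1} \tr a(\omega_l) \, 1,
\]
which tends to $\tau(\iota_n(a)) 1$ in $\A$ as $m \to \infty$. Since the $A_m$ are contractions, $A_m(x) \to \tau(x) 1$ for every $x \in \Sim$. It follows that $\tau$ is the only trace on $\Sim$ and that it vanishes on every proper closed ideal.

Let $I$ be such an ideal, and fix $i,j \in \posints$. For $m$ with $2^m \geq i,j$, let $e_{l,l'}$ be the images under $\iota_{m+1}$ of the scalar matrix units, and define
\[
  \psi_m(x) := \tau \Bigg( \sum_{l=1}^{2^{m+1}} e_{l,2^m+i} \, x \, e_{2^m+j,l} \Bigg) \qquad (x \in \Sim).
\]
Then $\psi_m$ vanishes on $I$. The summands have norm at most $\| x \|$ and act on disjoint coordinate subspaces of $\ell^p(X)$, so that $\| \psi_m \| \leq 1$. If $x = \iota_m(b) = \iota_{m+1}(\varphi_m(b))$, then the sum equals $b_{i,j}(\omega_m) 1$, i.e., $\psi_m(x) = x_{i,j}(\omega_m)$. By density,
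\[
  \psi_m(x) - x_{i,j}(\omega_m) \to 0 \qquad (x \in \Sim).
\]
For $x \in I$, we thus have $x_{i,j}(\omega_m) \to 0$, so that $x_{i,j}$ vanishes on $K$ and is therefore zero. Hence, $I = \{0\}$. Being unital, $\Sim$ is simple.

Finally, suppose that $\A$ is the permutation algebra spanned by $G_0 \subset G_1 \subset \cdots$, where we may assume that $-1 \in G_0$. The blocks $M_{\hat{g} \circ \alpha_j}$ of $g \in G_n$ are signed permutation matrices, so that $g(\omega) = \pm 1$ for all $\omega \in K$. Let $G_n'$ be the finite group of those matrices in $\Mat_{2^n}(\A)$ that have exactly one non-zero entry in each row and column, this entry lying in $G_n$. Then $\varphi_n(G_n') \subset G_{n+1}'$, the span of $G_n'$ is $\Mat_{2^n}(\operatorname{span} G_n)$, and $\iota_n(G_n')$ consists of signed permutation matrices. So $\Sim$ is a permutation algebra.
\end{proof}

As $\iota_0 \circ C_0$ is a projection from $\Sim(\balpha)$ onto a copy of $\A(\balpha)$, Theorem \ref{main} now yields:

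\begin{theorem} \label{simple}
Suppose that $\ell^p(E)$ is not isomorphic to a Hilbert space. Then every closed subspace of $c_0$ is isomorphic to a complemented subspace of a simple permutation algebra on $\ell^p(E)$ with a unique trace. In particular, for $p \in [1,\infty) \setminus \{2\}$, there is a separable, simple, unital, $1$-amenable closed subalgebra of $\B(\ell^p)$ with a unique trace and without the approximation property.
\end{theorem}

\section{$p$-Nuclearity without amenability}

From now on, $E = \comps$. A linear map between algebras of operators on $\ell^p$-spaces is \emph{$p$-completely contractive} if it is contractive when applied entrywise to matrices of any size. The following notion comes from \cite{ALR}:

\begin{definition}
A closed subalgebra $\A$ of $\B(\ell^p)$ is \emph{$p$-nuclear} if $\id_\A$ is a pointwise limit of maps $\Psi \circ \Phi$, where $\Phi \colon \A \to \B(\ell^p_n)$ and $\Psi \colon \B(\ell^p_n) \to \A$ are $p$-completely contractive and $n \in \posints$ may vary.
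\end{definition}

The algebras without the approximation property that we have constructed are not isomorphic, even as Banach spaces, to $p$-nuclear ones. The implication in the other direction breaks down for a simpler reason.

\begin{theorem} \label{haagerup}
For $p \in [1,\infty) \setminus \{2\}$, there is a simple, unital, $p$-nuclear closed subalgebra of $\B(\ell^p)$ with a unique trace that is not amenable.
\end{theorem}

\begin{proof}
Let $K$ be the one-point compactification of $\posints \times \F$, and define $\alpha_k \colon H_k \to K$ by $\alpha_k(s) := (k,q_k(s))$ for $k \in \posints$. This is a system $\balpha$, because $f \circ \alpha_k$ is the constant $f(\infty)$ for $f \in \LC(K)$ and large $k$. Set $\Nuc := \A(\balpha)$ and $\Sim := \Sim(\balpha)$. By Proposition \ref{goodearl}, $\Sim$ is simple with a unique trace.

The matrices $M_\chi$ for $\chi \in \hat{H}_k$ and the matrices of the maps $f \mapsto f \circ \gamma$ for $\gamma \in \Gamma_k$ generate a finite group of signed permutation matrices. Its commutant consists of the $M_f$ with $\Gamma_k$-invariant $f$, and so equals $\operatorname{span} \{ 1, W_k \}$ by Lemma \ref{witt}. Averaging the conjugations by this group gives a $p$-completely contractive projection $R_k$ from $\B(\ell^p(\hat{H}_k))$ onto $\operatorname{span} \{ 1, W_k \}$. For $a = \bigoplus_k a_k \in \Nuc$, let
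\[
  \Phi_m(a) := a_1 \oplus \cdots \oplus a_m \oplus a(\infty).
\]
For a scalar matrix $b$ of the same size, with diagonal blocks $b_1, \ldots, b_m$ and last diagonal entry $b_\infty$, let
\[
  \Psi_m(b) := R_1(b_1) \oplus \cdots \oplus R_m(b_m) \oplus b_\infty 1 \oplus b_\infty 1 \oplus \cdots \in \Nuc.
\]
In view of (\ref{eval}), the maps $\Phi_m$, $\Psi_m$, $\iota_n$, and $C_n$ are $p$-completely contractive. Moreover, $\Psi_m \circ \Phi_m \to \id_\Nuc$ and $\iota_n \circ C_n \to \id_\Sim$ pointwise. Applying $C_n$, then $\Phi_m$ and $\Psi_m$ entrywise, and then $\iota_n$, we see that $\Sim$ is $p$-nuclear.

Assume that $\Sim$ has an approximate diagonal $(\bd_\lambda)_\lambda$, bounded by $C$, with $\Delta \bd_\lambda = 1$. Fix $k \in \posints$. By (\ref{eval}), entrywise evaluation at $(k,0)$ and at $(k,1)$ defines contractive unital homomorphisms $\rho_0, \rho_1 \colon \Sim \to \B(\ell^p)$. Let $b \in \Mat_n(\Nuc)$ have the values $b^0$ and $b^1$ at these two points. By (\ref{twovalued}), $b$ has the direct summand
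\[
  \tfrac{1}{2} (b^0 + b^1) \tensor 1 + \tfrac{1}{2} (b^0 - b^1) \tensor W_k,
\]
whence $w_k \| b^0 - b^1 \| \leq 4 \| b \|$. Applying this to the corners of elements of $\Sim$ gives $\| \rho_0 - \rho_1 \| \leq 4/w_k$. The operators $u_\lambda := \Delta((\rho_0 \tensor \rho_1) \bd_\lambda)$ therefore satisfy
\[
  \| u_\lambda - 1 \| \leq 4C/w_k \qquad\text{and}\qquad \rho_0(x) u_\lambda - u_\lambda \rho_1(x) \to 0 \quad (x \in \Sim).
\]
Let $f$ be the indicator function of $\{(k,0)\}$, and let $e := \iota_0(\pi(f))$. Then $\rho_0(e)$ and $\rho_1(e)$ are distinct diagonal matrices with entries in $\{0,1\}$. Hence,
\[
  1 = \| \rho_0(e) - \rho_1(e) \| \leq \limsup_\lambda \big( \| \rho_0(e)(1-u_\lambda) \| + \| (u_\lambda - 1) \rho_1(e) \| \big) \leq 8C/w_k.
\]
For large $k$, this contradicts Lemma \ref{walsh}(ii).
\end{proof}

\section{An operator on $\ell^p$ that lies in no amenable algebra}

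By Corollary \ref{noAP}, the failure of the approximation property cannot be the reason why $\B(\ell^p)$ is not amenable for $p \neq 2$. The Walsh matrices supply another one. Let
\[
  T := \bigoplus_{k=1}^\infty w_k^{-1} W_k \in \B(\ell^p).
\]

We need the Marcinkiewicz--Zygmund inequality (\cite{MZ}): if $q \in [1,\infty]$ and $a$ is a bounded operator between two $L^q$-spaces, then
\begin{equation} \label{mz}
  \Big\| \Big( \sum_{j=1}^n |a \xi_j|^2 \Big)^{1/2} \Big\|_q \leq \| a \| \Big\| \Big( \sum_{j=1}^n |\xi_j|^2 \Big)^{1/2} \Big\|_q
\end{equation}
for all $\xi_1, \ldots, \xi_n$ in its domain. We write $p'$ for the exponent conjugate to $p$. For a Banach space $X$ and $\bd \in \B(X,\ell^p) \Tensor \B(\ell^p,X)$, the expressions $T \cdot \bd$, $\bd \cdot T$, and $\Delta \bd$ are defined by composition as before.

\begin{theorem} \label{gap}
Let $p \in [1,\infty) \setminus \{2\}$, let $X = L^p(\mu)$ for some measure $\mu$, and let $\bd \in \B(X,\ell^p) \Tensor \B(\ell^p,X)$. Then
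\[
  \| T \cdot \bd - \bd \cdot T \| \geq 1 - \| \Delta \bd - \id_{\ell^p} \|.
\]
\end{theorem}

\begin{proof}
If $p > 2$, take adjoints and flip the tensor factors. As $T^\ast$ is the operator $T$ belonging to $p'$, this reduces the claim to the case $p < 2$, which we now consider.

By continuity, we may suppose that $\bd = \sum_{i=1}^N a_i \tensor b_i$ with $\| b_i \| \leq 1$. Set $C := \sum_i \| a_i \|$. The ranges of the $b_i$ are supported on a $\sigma$-finite set. Compressing to it leaves $\Delta \bd$ unchanged and does not increase $\| T \cdot \bd - \bd \cdot T \|$, so that we may take $\mu$ to be $\sigma$-finite.

Fix $k \in \posints$ and $L > 0$. Let $n := 4^k$, let $\delta_1, \ldots, \delta_n$ be the standard unit vectors of the $k$-th block, and let $\Av$ denote the average over $j = 1, \ldots, n$. The vector $\xi_j := T \delta_j$ has the entries $\pm n^{-1/p}$ on the $k$-th block and vanishes elsewhere. Let $\eta_j \in \ell^{p'}$ have the same support and the same signs, with entries of modulus $n^{-1/p'}$. Then $\| \eta_j \|_{p'} = 1$, and the orthogonality of $W_k$ yields $T^\ast \eta_j = \delta_j$.

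Define
\[
  f_j := \sum_{i=1}^N |b_i \delta_j|, \qquad g := (\Av f_j^p)^{1/p}, \qquad\text{and}\qquad S_j := \{ f_j > Lg \}.
\]
Then $\| g \|_p \leq N$, and $\Av 1_{S_j} \leq L^{-p}$ pointwise by Chebyshev's inequality. Let $P_j \in \B(X)$ be multiplication by $1_{S_j}$. The formula
\[
  \beta(a \tensor b) := \Av \langle a P_j b \delta_j, \eta_j \rangle
\]
defines a functional of norm at most one on $\B(X,\ell^p) \Tensor \B(\ell^p,X)$.

We first estimate $\beta(\bd \cdot T) = \sum_i \Av \langle a_i P_j b_i \xi_j, \eta_j \rangle$. By H\"older's inequality in $j$, followed by (\ref{mz}),
\[
  \Av \| P_j b_i \xi_j \|_p^p \leq \int (\Av 1_{S_j})^{1-p/2} (\Av |b_i \xi_j|^2)^{p/2} \, d\mu
  \leq L^{-p(1-p/2)} \big\| (\Av |\xi_j|^2)^{1/2} \big\|_p^p = L^{-p(1-p/2)}.
\]
Consequently,
\begin{equation} \label{right}
  | \beta(\bd \cdot T) | \leq C L^{p/2-1}.
\end{equation}

On the other hand, $T^\ast \eta_j = \delta_j$ implies
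\[
  \beta(T \cdot \bd) = \Av \langle (\Delta \bd) \delta_j, \delta_j \rangle - \sum_{i=1}^N \Av \langle (1-P_j) b_i \delta_j, a_i^\ast \delta_j \rangle.
\]
Since $|(1-P_j) b_i \delta_j| \leq Lg$, another application of (\ref{mz}) shows that the $i$-th term of the last sum has modulus at most
\[
  L \int g \, (\Av |a_i^\ast \delta_j|^2)^{1/2} \, d\mu \leq LN \| a_i \| \big\| (\Av |\delta_j|^2)^{1/2} \big\|_{p'} = LN \| a_i \| \, n^{1/p'-1/2}.
\]
Together with (\ref{right}), this gives
\[
  \| T \cdot \bd - \bd \cdot T \| \geq 1 - \| \Delta \bd - \id_{\ell^p} \| - CLN n^{1/p'-1/2} - C L^{p/2-1}.
\]
As $p < 2 < p'$, the claim follows on letting first $k \to \infty$ and then $L \to \infty$.
\end{proof}

\begin{corollary} \label{noembed}
Let $p \in [1,\infty) \setminus \{2\}$. Then:
\begin{items}
\item no amenable closed subalgebra of $\B(\ell^p)$ contains $T$;
\item for no measure $\mu$ is there a bounded injective homomorphism from $\B(\ell^p)$ into an amenable closed subalgebra of $\B(L^p(\mu))$.
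\end{items}
\end{corollary}

\begin{proof}
In both cases, we may adjoin the identity operator to the amenable algebra $\A$ in question and take an approximate diagonal $(\bd_\lambda)_\lambda$ with $\Delta \bd_\lambda = 1$. Then (i) is immediate from Theorem \ref{gap}.

For (ii), let $\theta \colon \B(\ell^p) \to \A$ be such a homomorphism, and let $X := L^p(\mu)$. Write $\xi \odot \eta$ for the rank one operator $\zeta \mapsto \langle \zeta, \eta \rangle \xi$. The idempotent $\theta(\delta_1 \odot \delta_1)$ fixes some $v \neq 0$; choose $v^\ast \in X^\ast$ with $\langle v, v^\ast \rangle = 1$. Define $U \in \B(\ell^p,X)$ and $V \in \B(X,\ell^p)$ by
\[
  U \xi := \theta(\xi \odot \delta_1) v \qquad\text{and}\qquad \langle Vf, \eta \rangle := \langle \theta(\delta_1 \odot \eta) f, v^\ast \rangle
\]
for $\xi \in \ell^p$, $f \in X$, and finitely supported $\eta$. Then $VU = \id_{\ell^p}$, $\theta(T) U = UT$, and $V \theta(T) = TV$. Let $\bd_\lambda'$ be the image of $\bd_\lambda$ under $a \tensor b \mapsto Va \tensor bU$. We obtain $\Delta \bd_\lambda' = \id_{\ell^p}$ and $T \cdot \bd_\lambda' - \bd_\lambda' \cdot T \to 0$, contradicting Theorem \ref{gap}.
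\end{proof}

\begin{remarks}
\item Corollary \ref{noembed} contains the non-amenability of $\B(\ell^p)$ for $p \neq 2$, which is due to Read for $p = 1$ and to Runde for $p > 1$. A different approach for $p > 1$, through convolution operators, is proposed in \cite{DN}.
\item The idea of playing the inclusion $\ell^p \to \ell^2$ against a splitting of vectors into a concentrated and a flat part appears in the last section of \cite{DR}, where it stops short of a contradiction. Y.\ Choi's proof that $\B(L^1)$ is not amenable (\cite{Cho}) is in a similar spirit, and he asks there whether it can be adapted to $\ell^1$. What is new in the proof of Theorem \ref{gap} is that the splitting, given by the projections $P_j$, is chosen after the tensor $\bd$.
\item The other half of the Hilbert space argument is S.\ Wassermann's theorem that nuclear von Neumann algebras are subhomogeneous (\cite{Was}). We do not know whether it survives, i.e., whether for $p \in (1,\infty) \setminus \{2\}$ every amenable, weak$^\ast$ closed subalgebra of $\B(\ell^p)$ has irreducible representations of bounded finite dimension only.
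\end{remarks}

\end{document}
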